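\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\d{\mathrm{d}}
\def\one{\mathbf{1}}
\def\mm{\mathfrak{m}}
\def\QQ{\mathcal{Q}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Phase Retrieval for Convex Bodies up to Dimension Six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{covariogram, phase retrieval, zero-flipping, Hardy spaces}

\begin{abstract}
We study the recovery of a convex body $K\subset\R^n$ from $|\widehat{\one_K}|$, or equivalently from its covariogram. Reflecting a direct summand of $K$ does not change these data. We prove that for $n\leq6$ this is the only ambiguity, apart from translations. In every dimension, we prove that $K$ is determined up to translation and reflection if its surface area measure has connected support. No regularity is assumed. To do so, we describe the solutions by zero-flipping and locate the flipped zeros by means of the inner-outer factorization on complex lines. The full classification for $n\geq7$ remains open.
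\end{abstract}
\maketitle

\section{Introduction}

The covariogram of a convex body $K\subset\R^n$ is the function $g_K(x)=|K\cap(K+x)|$. Its Fourier transform is $|\widehat{\one_K}|^2$, so recovering $K$ from $g_K$ is a phase retrieval problem. It arises in stochastic geometry and in the diffraction of quasicrystals; see the survey \cite{Bi23}. Matheron \cite{Ma} asked whether $g_K$ determines $K$ among convex bodies, up to translations and the reflection $K\mapsto-K$. When it does, we say that $K$ is \emph{determined}.

The answer is positive in the plane (Averkov and Bianchi \cite{AB}) and for polytopes in $\R^3$ (Bianchi \cite{Bi09}). Liu, Lu, Sun and Yang \cite{LLSY} recently proved it for all bodies in $\R^3$. In higher dimensions it is positive for bodies of class $C^r$ with positive curvature, where $r\geq8$ depends on $n$ \cite{Bi16}. It is negative in general for $n\geq4$ \cite{Bi05}: if $P$ and $Q$ lie in complementary subspaces, the direct sums
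\begin{equation}\label{eq:flip}
K=P\oplus Q\qquad\text{and}\qquad H=P\oplus(-Q)
\end{equation}
have the same covariogram. As pointed out in \cite{Bi09}, the problem must then be asked for directly indecomposable bodies. Our aim is to decide whether \eqref{eq:flip} is the only ambiguity. We know of no published answer in any dimension $n\geq4$.

Let us first recall the one-dimensional method. Akutowicz \cite{Ak} and Walther \cite{Wa} showed that band-limited functions with the same modulus differ by replacing some zeros with their conjugates. McDonald \cite{Mc} put this in the form $f=uv$, $g=uv^*$. Jaming, Kellay and Perez \cite{JKP} obtained the same form for functions holomorphic only in a strip, by using the inner-outer factorization in place of Hadamard's. We follow their idea. We write $\widehat{\one_K}=ab$ and $\widehat{\one_H}=a\check b$, where $\check b(\zeta)=b(-\zeta)$, and read the position of the flipped zeros from the Blaschke and outer factors on half-planes. Factorization in several variables appears in \cite{SH}. The zeros of $\widehat{\one_K}$ were used for smooth bodies by Kobayashi \cite{Ko} and Bianchi \cite{Bi16}.

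The factorization yields convex sets with $K=A+B$ and $H=A-B$. On real lines, the flipped zeros control the odd part of the surface area measure. This suffices for $n\leq3$, where we claim nothing new and where our argument may overlap with \cite{LLSY}. From dimension five on, however, $A$ and $B$ may share directions, and $A+B$ need not be a direct sum. Our main new ingredient, Lemma \ref{lem:faces}, comes from lines shifted in an imaginary direction. It shows that opposite faces of $K$ have the same projection along the shared directions.

This has two consequences. In Corollary \ref{cor:connected} we show, in every dimension, that $K$ is determined if its surface area measure has connected support. In Theorem \ref{th:six} we show that \eqref{eq:flip} is the only ambiguity for $n\leq6$. The same holds for every $n$ if the odd part of that measure is not concentrated on a subspace of codimension two. We do not settle the general case for $n\geq7$.

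Section 2 contains the estimates on Hardy spaces and on $\widehat{\one_K}$. In Section 3 we locate the flipped zeros, and in Section 4 we draw the geometric conclusions.

\section{Preliminaries}

\subsection{Notation}

Let $n\geq2$. For a compact convex set $K$, we write $h_K$ for its support function, $w_K(u)=h_K(u)+h_K(-u)$ for its width, and $K^u=\{x\in K:x\cdot u=h_K(u)\}$ for its face in the direction $u$. We put $d_u(x)=h_K(u)-x\cdot u$.

If $K$ is a convex body, $\sigma$ is the area measure on $\partial K$ and $\nu$ is the outer normal. The surface area measure is $S_K=\nu_*\sigma$, and $S_K^o=S_K-S_{-K}$ is its odd part. One has $\int u\,\d S_K=0$, and $S_K$ determines $K$ up to translation by Minkowski's theorem \cite{Sc}. We set
$$
F(\zeta)=\int_Ke^{-ix\cdot\zeta}\,\d x\quad(\zeta\in\C^n),\qquad\Lambda(\eta)=\log F(i\eta)\quad(\eta\in\R^n).
$$
For $y\in K$, $0<\kappa\leq1$ and $f\geq0$, convexity gives
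\begin{equation}\label{eq:hom}
\int_Kf\,\d x\geq\kappa^n\int_Kf\big(y+\kappa(x-y)\big)\,\d x.
\end{equation}
The function $\Lambda$ is convex, $|F(\xi+i\eta)|\leq e^{\Lambda(\eta)}$, and by \eqref{eq:hom}
\begin{equation}\label{eq:Lambda}
h_K(\eta)-n\log(2+|\eta|)-C\leq\Lambda(\eta)\leq h_K(\eta)+C.
\end{equation}
Zeros are always counted with multiplicity.

\subsection{Hardy Spaces on the Half-Plane}

We refer to \cite{Koo} for this subsection. Let $P_z$ denote the Poisson integral at $z\in\C_+$. Let $\varphi$ be entire and bounded on $\C_+$, with $\log|\varphi(iy)|=o(y)$ as $y\to+\infty$. Then $\varphi$ has no singular inner factor, and its inner-outer factorization reads
\begin{equation}\label{eq:io}
\sum_{\varphi(\lambda)=0,\ \im\lambda>0}\log\Big|\frac{z-\bar\lambda}{z-\lambda}\Big|=P_z[\log|\varphi|]-\log|\varphi(z)|.
\end{equation}
By \eqref{eq:Lambda}, this applies to $e^{i\lambda h_K(v)}F(i\eta+\lambda v)$ for all real $\eta$ and $v\neq0$. The summand at $z=iT$ is $p_T(\lambda)=\log|(\lambda+iT)/(\lambda-iT)|$. It has the sign of $\im\lambda$, and
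\begin{equation}\label{eq:p}
\frac{2T|\im\lambda|}{(T+|\lambda|)^2}\leq|p_T(\lambda)|\leq\frac{2T|\im\lambda|}{(T-|\lambda|)^2}.
\end{equation}

Put $\mm(z)=z^n(z+i)^{-2n}$ and $\|\varphi\|=\|\mm\varphi\|_{L^2(\R)}$. Jensen's inequality gives
\begin{equation}\label{eq:jensen}
P_i[\log|\varphi|]\leq\log\|\varphi\|+C,
\end{equation}
so $|\varphi(i)|\leq C\|\varphi\|$ for $\varphi\in H^\infty(\C_+)$. A limit of such functions in this norm lies in $\mm^{-1}H^2(\C_+)$. It is therefore either zero or non-zero almost everywhere, with a Poisson integrable logarithm. Finally, if $\varphi$ is entire, $|\varphi(z)|\lesssim e^{AR|\im z|}$ and $R\geq|t|$, then
\begin{equation}\label{eq:shift}
\|\varphi(\cdot+it/R)\|\leq C_{A,t}\|\varphi\|.
\end{equation}
For $t>0$ this holds because $\mm(z)e^{iARz}\varphi(z)\in H^2(\C_+)$. The case $t<0$ is symmetric.

\subsection{Fourier Transforms of Convex Bodies}

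The first estimate below is the classical trace inequality.

\begin{lemma}\label{lem:energy}
Let $R\geq1$, $f\in L^2(\sigma)$, $\psi\in C^1(\R^n)$ and $\chi\in C_c^\infty(\R^n\setminus\{0\})$. Then
\begin{gather}
\int(1+|\xi|/R)^{-2}|\widehat{f\sigma}|^2\,\d\xi\leq CR\|f\|^2_{L^2(\sigma)},\label{eq:trace}\\
\int\chi(\xi/R)|\xi|^2|\widehat{\psi\one_K}|^2\,\d\xi=(2\pi)^{n-1}R\int_{\partial K}|\psi|^2\int_\R\chi(s\nu)\,\d s\,\d\sigma+O(R^{1/2}).\label{eq:energy}
\end{gather}
The constants depend only on $n$, $\chi$, $\|\psi\|_{C^1(K)}$ and the radii of two concentric balls between which $\partial K$ lies.
\end{lemma}

\begin{proof}
Cover $\partial K$ by boundedly many graphs $x_n=\gamma(x')$ of concave Lipschitz functions. Plancherel's theorem in $x'$, for fixed $\xi_n$, gives \eqref{eq:trace}.

Since $i\xi\widehat{\psi\one_K}=\widehat{\one_K\nabla\psi}-\widehat{\psi\nu\sigma}$, we may replace the left side of \eqref{eq:energy}, up to $O(R^{1/2})$, by
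$$
R^n\iint\widehat\chi(R(x-y))\,\psi(x)\overline{\psi(y)}\,\nu(x)\cdot\nu(y)\,\d\sigma(x)\,\d\sigma(y).
$$
After a partition of unity, this is, up to $O(1)$, a sum of integrals
$$
R\iint\widehat\chi\Big(z,R\big(\gamma(x')-\gamma(x'-z/R)\big)\Big)\,\alpha(x')\cdot\alpha'(x'-z/R)\,\d x'\,\d z.
$$
Here $\alpha,\alpha'$ are bounded and compactly supported and, like $\nabla\gamma$, of bounded variation. Replacing the last argument of $\widehat\chi$ by $z\cdot\nabla\gamma(x')$, and $\alpha'(x'-z/R)$ by $\alpha'(x')$, therefore costs $O(1)$. We conclude with the identity $\int\widehat\chi(z,z\cdot\nabla\gamma)\,\d z=(2\pi)^{n-1}\int\chi(-t\nabla\gamma,t)\,\d t$.
\end{proof}

We note two consequences. Applying \eqref{eq:jensen} to $z\mapsto\int fe^{izRd_u}\d\sigma$, and then \eqref{eq:trace}, we get
\begin{equation}\label{eq:caps}
R^{n-1}\int_{S^{n-1}}\Big|\int_{\partial K}fe^{-Rd_u}\,\d\sigma\Big|^2\d u\leq C\|f\|^2_{L^2(\sigma)}.
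\end{equation}
Next, let $\phi$ be continuous on $(0,\infty)\times S^{n-1}$ with $|\phi(s,u)|\leq Cs(1+s)^{-4}$. For $t\in\R$ and $\eta\in\R^n$, as $R\to\infty$,
\begin{multline}\label{eq:W}
R^{n+1}\iint\phi(s,u)s^{n+1}\big|F((Rs+it)u+i\eta)\big|^2\d s\,\d u\\
\longrightarrow(2\pi)^{n-1}\sum_\pm\int_0^\infty\!\!\int_{\partial K}\phi(s,\pm\nu)e^{2(\eta\pm t\nu)\cdot x}\,\d\sigma\,\d s.
\end{multline}
Indeed, expand $e^{tu\cdot x}$ in a power series and polarize \eqref{eq:energy}. The tails and the approximation of $\phi$ are controlled by \eqref{eq:trace}.

We now show that, at frequency $R$, only the points within $O(1/R)$ of the two supporting hyperplanes matter.

\begin{lemma}\label{lem:middle}
Let $P$ be a convex body and $\Gamma$ a measurable cone. For $\xi\in\Gamma$, let $\psi_\xi\in C_c^\infty(c,1-c)$ depend measurably on the direction of $\xi$ alone, with uniformly bounded derivatives. Put $\tau_\xi(x)=(h_P(\xi)-x\cdot\xi)/w_P(\xi)$ and $\Psi(\xi)=\int_P\psi_\xi(\tau_\xi(x))e^{-ix\cdot\xi}\d x$. Then
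$$
\int_\Gamma w_P(\xi)^{5/4}|\Psi(\xi)|^2\,\d\xi\leq C|P|,
$$
with $C$ independent of $P$ and $\Gamma$.
\end{lemma}

\begin{proof}
The statement is affine invariant. By John's theorem we may assume that $\partial P$ lies between the balls of radii $1$ and $n$. Cover the sphere by boundedly many caps $\omega$, with centres $u_0$, such that $|\tau_u-\tau_{u_0}|<c/4$ on $P$ for all $u$ in the doubled cap $2\omega$. Let $\psi$ be a smooth function of $\tau_{u_0}$, equal to $1$ on $[3c/4,1-3c/4]$ and supported in $(c/2,1-c/2)$.

No point of $\partial P\cap\supp\psi$ has a normal in $\pm2\omega$. Thus \eqref{eq:energy}, with a vanishing main term, applies on each dyadic shell and gives
$$
\int_\omega\int_\R(1+|r|)^{n+1/4}|\widehat{\psi\one_P}(ru)|^2\,\d r\,\d u\leq C.
$$
For $u\in\omega\cap\Gamma$, $\Psi(ru)$ is the convolution in $r$ of $\widehat{\psi\one_P}(ru)$ with a uniformly rapidly decreasing kernel. So it satisfies the same bound.
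\end{proof}

Fix a smooth $\psi_0:\R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $T\geq1$ put
$$
F_\pm^T(s)=\int_K\psi_0(Rd_{\pm u}/T)\,e^{\pm isRd_{\pm u}}\,\d x,
$$
and define $F_0^T$ by
$$
F(Rsu)=e^{-iRsh_K(u)}F_+^T(s)+e^{iRsh_K(-u)}F_-^T(s)+F_0^T(s).
$$

\begin{lemma}\label{lem:coherence}
There are $c,C>0$ such that, for $1\leq T\leq cR$,
$$
R^{n+1}\int_{S^{n-1}}\big(\|F_0^T\|^2+\|F_\pm^{2T}-F_\pm^T\|^2\big)\,\d u\leq CT^{-1/4}.
$$
\end{lemma}

\begin{proof}
We use the cap covering of Ewald, Larman and Rogers \cite{ELR}, which we recall. For small $\delta$, let $C_u=\{x\in K:d_u\leq8\delta\}$. Let $E_u$ be the cap $C_u$ shrunk by the factor $1/2$ about its centroid. A non-negative affine function on $C_u$ is at most $n+1$ times its value at the centroid, hence at most $2(n+1)$ times its value at any point of $E_u$. So if $E_u$ meets $E_v$, then $d_v\leq c_1\delta$ on $C_u$ and $d_u\leq c_1\delta$ on $C_v$, where $c_1=16(n+1)$.

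Choose a maximal disjoint family $E_{u_i}$ and put $P_i=\{x\in K:d_{u_i}\leq c_1\delta\}$. The set $P_i$ lies in the dilate of $C_{u_i}$ by $c_1/8$ about a point of $K^{u_i}$. The $E_{u_i}$ lie within $8\delta$ of $\partial K$, so $\sum|P_i|\leq C\delta$. Moreover, for each $u$ there is an $i$ with $C_u\subset P_i$ and $8\delta\leq w_{P_i}(u)\leq C\delta$.

Let $F_\delta(\xi)=\int_K[\psi_0(d_u/2\delta)-\psi_0(d_u/\delta)]e^{-ix\cdot\xi}\d x$, where $u=\xi/|\xi|$. The bracket vanishes unless $\delta\leq d_u\leq4\delta$. Lemma \ref{lem:middle}, applied to each $P_i$, gives $\int|\xi|^{5/4}|F_\delta|^2\d\xi\leq C\delta^{-1/4}$. In polar coordinates, this implies that the function $s\mapsto F_\delta(Rsu)$, $s>0$, contributes at most $C(R\delta)^{-1/4}$ to the integral in the statement. Negative $s$ follow by conjugation.

Taking $\delta=T/R$ bounds $F_\pm^{2T}-F_\pm^T$. The function $F_0^T$ is a sum of such pieces, at both ends and with $\delta=2^kT/R$, and of one central piece, to which Lemma \ref{lem:middle} applies with $P=K$. The triangle inequality finishes the proof.
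\end{proof}

\section{Phase Retrieval for Convex Bodies}

\subsection{Reduction of the Problem}

From now on, $K$ and $H$ are convex bodies with $g_K=g_H$, and $G=\widehat{\one_H}$. The supports of the covariograms agree, so $w_K=w_H=:w$. We also have $F(0)=G(0)$ and $F\check F=G\check G$ on $\C^n$.

\begin{lemma}\label{lem:factor}
There are entire functions $a,b$ of exponential type such that $F=ab$ and $G=a\check b$, and such that $|a|$ and $|b|$ are invariant under $\zeta\mapsto-\bar\zeta$.
\end{lemma}

\begin{proof}
The divisor of $F/G$ is odd, and its positive part is dominated by the divisor of $F$. By the Lelong--Stoll theorem \cite[Chapter 3]{LG}, a positive divisor of order at most $1$ is the divisor of an entire function of order at most $1$. Let $b_0$ be such a function for this positive part. Then $F=a_0b_0$ and $G=a_0\check b_0e^q$, where $a_0,q$ are entire and $q$ may be taken odd. Put $a=a_0e^{q/2}$ and $b=b_0e^{-q/2}$.

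The function $b\check b=b_0\check b_0$ is even, so Hadamard's theorem gives $(b\check b)(\lambda\zeta)=b(0)^2\prod(1-\lambda^2/\lambda_k^2)$. The $\lambda_k$ are among the zeros of $F(\lambda\zeta)$, of which at most $C|\zeta|r$ lie in $|\lambda|\leq r$. Thus $b\check b$ has exponential type. Its modulus is invariant under $\zeta\mapsto-\bar\zeta$, since $|F|$ and $|G|$ are. The same then holds for the entire quotients $b^2=b\check bF/G$ and $a=F/b$.
\end{proof}

In particular, on a line $\C u$ with $u$ real, the zeros of $G$ are those of $a$ together with the conjugates of those of $b$.

Given $R_j\to\infty$, we say that families $Z_j\subset\C$ have \emph{density} $\mu$ if $R_j^{-1}\sum_{\lambda\in Z_j}\delta_{\lambda/R_j}$ converges vaguely on $\C$ to the measure $\mu(s)\,\d s$ on $\R$.

\begin{lemma}\label{lem:macro}
There are compact convex sets $A,B$ with $K=A+B$ and $H=A-B$, a sequence $R_j\to\infty$ and a Borel function $\theta:\R\times S^{n-1}\to[0,1]$, even in its first variable, with the following properties. Put $L_1=\{w_B=0\}$ and $L_2=\{w_A=0\}$. Let $u_j\to u$ in $S^{n-1}$ and $\eta\in\R^n$.
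\begin{enumerate}
\renewcommand{\theenumi}{\roman{enumi}}
\item The zeros of $b(\lambda u_j+i\eta)$ have density $\theta(\cdot,u)w(u)/2\pi$. Those of $a(\lambda u_j+i\eta)$ have density $(1-\theta(\cdot,u))w(u)/2\pi$.
\item If $\theta(\cdot,u)=0$ a.e., then $u\in L_1$. If $\theta(\cdot,u)=1$ a.e., then $u\in L_2$.
\item For $e\in L_1$, the zeros of $\tau\mapsto b(iR_ju_j+\tau e)$ have density $0$. The same holds for $a$ and $L_2$.
\item For real $v$, $\log|b(iTv+i\eta)|-\log|b(iTv-i\eta)|=o(T)$ as $T\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The plurisubharmonic functions $\phi_R=R^{-1}\log|b(R\,\cdot)|$ and $\phi'_R=R^{-1}\log|a(R\,\cdot)|$ are relatively compact in $L^1_{loc}$. Call a limit $(\phi,\phi')$ along a sequence $R_j\to\infty$ a \emph{blow-down}. It satisfies $\phi,\phi'\leq C|\zeta|$ and $\phi+\phi'\leq h_K(\im\zeta)$.

By Hartogs' lemma \cite[Theorem 4.1.9]{Ho}, $\limsup\phi_{R_j}(\zeta_j)\leq\phi(\zeta)$ whenever $\zeta_j\to\zeta$, and likewise for $\phi'$. Hence
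\begin{equation}\label{eq:hartogs}
\text{if }(\phi_{R_j}+\phi'_{R_j})(\zeta_j)\to h_K(\im\zeta),\text{ then }\phi_{R_j}(\zeta_j)\to\phi(\zeta)\text{ and }\phi'_{R_j}(\zeta_j)\to\phi'(\zeta).
\end{equation}
By \eqref{eq:Lambda} this applies to purely imaginary points. That proves (iv). Applied together with \eqref{eq:Lambda} for $H$, it gives
\begin{equation}\label{eq:KH}
\phi'(i\eta)+\phi(i\eta)=h_K(\eta),\qquad\phi'(i\eta)+\phi(-i\eta)=h_H(\eta).
\end{equation}

On the lines $\lambda u_j+i\eta/R_j$, the sum $\phi_{R_j}+\phi'_{R_j}$ tends to $h_K(\im\lambda\,u)$ in $L^1_{loc}(\C)$, by \eqref{eq:Lambda} and the maximum principle in each half-plane. By Hartogs' lemma the two terms then tend to $\phi(\lambda u)$ and $\phi'(\lambda u)$, and these add up to $h_K(\im\lambda\,u)$. Taking Laplacians defines $\theta$ and gives (i).

Let $\Phi$ be a limit of $(\log M)^{-1}\int_1^M\phi(t\zeta)t^{-2}\d t$ along a sequence $M\to\infty$, and define $\Phi'$ in the same way. Both are plurisubharmonic and positively homogeneous. As in \eqref{eq:hartogs}, the convergence is pointwise on every line $\C u$ with $u$ real.

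A positively homogeneous subharmonic function on $\C$ is convex, and $\Phi,\Phi'$ are even on $\R^n$. So they are non-negative on $\R^n$, and since their sum vanishes there, both vanish. By upper semicontinuity, $\limsup_{y\to\infty}\Phi(\xi+iy\eta)/y\leq\Phi(i\eta)$. The Phragm\'en--Lindel\"of theorem then gives $\Phi(\xi+i\eta)\leq\Phi(i\eta)$. Thus $\Phi(i\eta)=\sup_\xi\Phi(\xi+i\eta)$ is convex, and is the support function of a set $B$. Similarly $\Phi'(i\eta)=h_A(\eta)$. By \eqref{eq:KH}, $K=A+B$ and $H=A-B$.

If $\theta(\cdot,u)=0$, then $\phi(\lambda u)$ is harmonic of linear growth, hence real-linear, and $w_B(u)=0$. This and its counterpart for $a$ give (ii).

For (iii) we choose the blow-down. The real vectors $e$ with $\partial_e\bar\partial_e\phi=0$ form a subspace $N$, and $N\subset L_1$ by (ii). Define $N'\subset L_2$ from $\phi'$, and take a blow-down for which $\dim N+\dim N'$ is maximal.

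If $e\in L_1$, the bound $\Phi\leq h_B(\im\zeta)$ and Liouville's theorem show that $\partial_e\bar\partial_e\Phi=0$. The same holds for $\Phi'$ and $L_2$. By positivity of these measures, some sequence of dilates $t^{-1}(\phi,\phi')(t\,\cdot)$ converges to a pair whose subspaces contain $L_1$ and $L_2$. This pair is again a blow-down, so $N=L_1$ and $N'=L_2$. Hence $\phi(iu+\tau e)$ is harmonic in $\tau$ for $e\in L_1$. By \eqref{eq:hartogs} at $\tau=0$ and the maximum principle, $\phi_{R_j}(iu_j+\tau e)$ converges to it in $L^1_{loc}(\C)$. This gives (iii).
\end{proof}

Note that $L_1$ and $L_2$ are subspaces, and that $L_1\cap L_2=\{0\}$ because $w_A+w_B=w$.

\subsection{The Phase Retrieval Problem on a Line}

We use the following consequence of a theorem of Caravenna and Daneri \cite{CD}: $\sigma$-almost every $x\in\partial K$ lies in the relative interior of $K^{\nu(x)}$. With Lusin's theorem, this gives increasing compact sets $\mathcal G_k$ of smooth boundary points, with $\sigma(\partial K\setminus\mathcal G_k)\to0$, such that:
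\begin{itemize}
\item $x\mapsto K^{\nu(x)}$ is continuous on $\mathcal G_k$;
\item for some $c_k>0$, $x-c_k(y-x)\in K$ whenever $x\in\mathcal G_k$ and $y\in K^{\nu(x)}$.
\end{itemize}

Fix $e\in L_1$. For $R=R_j$ and $u\in S^{n-1}$ put
$$
V_K(u)=\int_Ke^{-Rd_u}\,\d x,\qquad M=V_K(u)+V_K(-u)+V_H(u)+V_H(-u).
$$
Since $RV_K(u)=\int e^{-Rd_u}\nu\cdot u\,\d\sigma$, the measures $R^{n+1}M^2\,\d u$ are bounded by \eqref{eq:caps}. The \emph{record} of $(R,u)$ consists of $u$ and of the following data, for $K$ and likewise for $H$:
\begin{itemize}
\item the images $m_\pm$ of $M^{-1}\one_K\,\d x$ under $Rd_{\pm u}$, which satisfy $\int e^{-\tau}\d m_\pm(\tau)\leq1$;
\item the numbers $\varepsilon_T=\|F_0^T\|/M$, for $T=1,2,4,\dots$;
\item the numbers $n_{\rho,t}=M^{-2}\|s\mapsto F((Rs+it)u+i\rho e)\|^2$, for $\rho,t\in\Z$;
\item the numbers $\ell_{k,\pm}=R\min_{\mathcal G_k}d_{\pm u}$.
\end{itemize}
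We take the vague topology on measures and let the numbers range over $[0,\infty]$. The records then lie in a compact metrizable space. Along a subsequence, the images of $R^{n+1}M^2\d u$ in this space converge weakly to a finite measure $\PP$.

Each point of $\supp\PP$ is the limit of the records of some sequence $(R_j,u_j)$, with $u_j\to u$. We call it a \emph{limit line}, and often drop the index $j$ from $R$ and $M$. To a limit line we attach $f_\pm(z)=\int e^{\pm iz\tau}\d m_\pm(\tau)$ for $\pm\im z>0$, and in the same way $g_\pm$ for $H$. By \eqref{eq:hom}, $\int e^{-y\tau}\d m_\pm\leq\max(1,y^{-n})$ for every record. So these integrals converge, and are the limits of the corresponding integrals along the sequence.

\begin{lemma}\label{lem:lines}
The following hold for $\PP$-almost every limit line, with constants that may depend on the line. The same statements hold for $H$.
\begin{enumerate}
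\renewcommand{\theenumi}{\roman{enumi}}
\item The functions $f_+(z)$ and $f_-(-z)$ lie in $\mm^{-1}H^2(\C_+)$. For each $t\in\R$, in the norm $\|\cdot\|$,
$$
M^{-1}F((Rs+it)u_j)=f_+(s)e^{-i(Rs+it)h_K(u_j)}+f_-(s)e^{i(Rs+it)h_K(-u_j)}+o(1).
$$
\item $n_{\rho,t}\leq C(2+|\rho|+|t|)^3\exp\big(2\max_\pm h_{K^{\pm u}}(\rho e+tu)\big)$.
\item If $f_\pm\not\equiv0$ and $\eta_j\to\eta$, then
$$
\liminf_j\big[\Lambda(\pm Ru_j+\eta_j)-Rh_K(\pm u_j)-\log M\big]\geq h_{K^{\pm u}}(\eta)-C\log(2+|\eta|).
$$
\end{enumerate}
Moreover, as measures in $(s,u)\in(0,\infty)\times S^{n-1}$,
\begin{equation}\label{eq:E}
\text{the image of }s^{n+1}|f_\pm(s)|^2\,\d s\,\d\PP\text{ is }(2\pi)^{n-1}\,\d s\,\d S_{\pm K}(u).
\end{equation}
\end{lemma}

\begin{proof}
Let $f_\pm^T(s)=\int\psi_0(\tau/T)e^{\pm is\tau}\d m_\pm$. For fixed $T$, these functions are uniformly bounded and Lipschitz, and depend continuously on the record. Lemma \ref{lem:coherence} gives
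$$
\int\big(\varepsilon_T^2+\|f_\pm^{2T}-f_\pm^T\|^2\big)\,\d\PP\leq CT^{-1/4}.
$$
Hence $\varepsilon_T\to0$ and $f_\pm^T\to f_\pm$ in norm, both almost everywhere and in $L^2(\PP)$. With \eqref{eq:shift} applied to $F_0^T$, this gives (i).

Insert the same decomposition in \eqref{eq:W}, with $\eta=0$. For fixed $T$, the cross term between $f_+^T$ and $f_-^T$ oscillates and tends to $0$ uniformly. Letting $T\to\infty$, we find that $s^{n+1}\big(|f_+|^2e^{2th_K(u)}+|f_-|^2e^{-2th_K(-u)}\big)\,\d s\,\d\PP$ has image
$$
(2\pi)^{n-1}\,\d s\,\big(e^{2th_K(u)}\d S_K+e^{-2th_K(-u)}\d S_{-K}\big).
$$
The values $t=0$ and $t=1$ give \eqref{eq:E}.

By \eqref{eq:W} and lower semicontinuity, the $\PP$-integral of $n_{\rho,t}\exp(-2\max_\pm h_{K^{\pm u}}(\rho e+tu))$ is bounded uniformly in $\rho,t$. Summing with the weights $(2+|\rho|+|t|)^{-3}$ gives (ii).

We prove (iii) for the sign $+$. If $\ell_{k,+}>T$, then
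$$
RV_K(u)\leq\int_{\partial K\setminus\mathcal G_k}e^{-Rd_u}\d\sigma+e^{-T/2}\int_{\partial K}e^{-Rd_u/2}\d\sigma.
$$
So \eqref{eq:caps} yields
$$
\int_{\{\ell_{k,+}>T\}}f_+(i)^2\,\d\PP\leq C\big(\sigma(\partial K\setminus\mathcal G_k)+e^{-T}\big).
$$
For almost every line with $f_+\not\equiv0$, some $\ell_{k,+}$ is therefore finite. Take $x_j\in\mathcal G_k$ with $Rd_{u_j}(x_j)\leq C$. Every limit point of $(x_j)$ has normal $u$, so $K^{\nu(x_j)}\to K^u$. Also $Rd_{u_j}\leq C(1+1/c_k)$ on $K^{\nu(x_j)}$. Apply \eqref{eq:hom} to $e^{-Rd_{u_j}(x)+\eta_j\cdot x}$, with $\kappa=1/(2+|\eta|)$ and with $y$ maximizing $\eta\cdot y$ on that face. This gives (iii) with $V_K(u_j)$ in place of $M$. Finally, $V_K(u_j)/M\to f_+(i)>0$.
\end{proof}

\begin{lemma}\label{lem:dichotomy}
For almost every limit line and almost every $s$,
\begin{equation}\label{eq:pair}
|f_+|^2+|f_-|^2=|g_+|^2+|g_-|^2,\qquad f_+\overline{f_-}=g_+\overline{g_-}.
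\end{equation}
Where $|f_+|\neq|f_-|$, we have $\theta(s,u)=0$ if $|g_+|=|f_+|$, and $\theta(s,u)=1$ if $|g_+|=|f_-|$.
\end{lemma}

\begin{proof}
As $|F|=|G|$ on $\R^n$, Lemma \ref{lem:lines}(i) shows that
$$
|f_++f_-e^{iRw(u_j)s}|^2-|g_++g_-e^{iRw(u_j)s}|^2\to0\quad\text{in }L^1_{loc}(0,\infty),
$$
and likewise for $s<0$. The Riemann--Lebesgue lemma gives \eqref{eq:pair}. In particular $\{|f_+|,|f_-|\}=\{|g_+|,|g_-|\}$ pointwise.

Suppose that $f_+\not\equiv0$. Along a subsequence, let $\mu$ be the density of the zeros of $F(\lambda u_j)$ in the closed upper half-plane. Fix $t<0$ and apply \eqref{eq:io} to
$$
\varphi_j(z)=M^{-1}e^{i(Rz+it)h_K(u_j)}F((Rz+it)u_j).
$$
The zeros just mentioned are at height at least $|t|/R$ in the variable $z$. So the lower limit of the left side of \eqref{eq:io} is at least $2\pi|t|P_z[\mu]$. On the right side, $\varphi_j(z)\to f_+(z)$. The mean of $\log|\alpha+\alpha'e^{ix}|$ over a period is $\log\max(|\alpha|,|\alpha'|)$. Applying Lemma \ref{lem:lines}(i) to $\log(|\varphi_j|+\delta)$ and letting $\delta\to0$, we obtain
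$$
2\pi|t|\,P_z[\mu]\leq P_z\big[\log\max(|f_+|,|f_-|e^{-w(u)t})\big]-\log|f_+(z)|.
$$
Take boundary values, and let $t$ run through a sequence tending to $0$. This gives $\mu=0$ almost everywhere on $\{|f_+|>|f_-|\}$. The same argument applies to the lower half-plane and to $G$.

Consider the set where $|f_+|>|f_-|$. Each zero of $b$ on the line, or else its conjugate, is a zero of $F$ or of $G$ in the closed upper half-plane. Hence $\theta=0$ where $|g_+|>|g_-|$. Each zero of $a$ is a zero of $F$ in the closed upper half-plane or a zero of $G$ in the lower one. Hence $\theta=1$ where $|g_+|<|g_-|$. The set where $|f_+|<|f_-|$ is treated symmetrically.
\end{proof}

\subsection{Shifted Lines}

The idea is now to compute one quantity twice, first from the zeros on a line parallel to $u$ and then from those on a line parallel to $e$.

\begin{lemma}\label{lem:faces}
Let $e\in L_1$. For $S_K$-almost every $u\notin L_1\cup L_2$, we have $h_{K^u}(e)=h_{K^{-u}}(e)$.
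\end{lemma}

\begin{proof}
By \eqref{eq:E}, it suffices to treat a limit line that satisfies Lemmas \ref{lem:lines} and \ref{lem:dichotomy}, with $u\notin L_1\cup L_2$ and $f_+\not\equiv0$. We may assume $e\neq0$.

Suppose that $f_-\equiv0$. Then $g_+\overline{g_-}=0$, so one of $g_\pm$ vanishes identically. By Lemma \ref{lem:dichotomy}, $\theta(\cdot,u)$ is then identically $0$ or identically $1$, contrary to Lemma \ref{lem:macro}(ii). So none of $f_\pm,g_\pm$ is zero, and Lemma \ref{lem:lines}(iii) holds for both signs and both bodies.

Let $\rho\geq2$ be an integer. Below, $O(\log\rho)$ denotes a quantity whose modulus has upper limit at most $C\log\rho$ as $j\to\infty$, with $C$ independent of $\rho$.

\emph{Step 1: the height of the zeros.} Let $t_K$ be an integer nearest to
$$
\rho\,\frac{h_{K^{-u}}(e)-h_{K^u}(e)}{w(u)},
$$
and define $t_H$ in the same way. For $\eta=\rho e+t_Ku$, the numbers $h_{K^u}(\eta)$ and $h_{K^{-u}}(\eta)$ differ by at most $w(u)$. Apply \eqref{eq:io} to $F((\lambda+it_K)u_j+i\rho e)$ at $\lambda=iR$ and at $\lambda=-iR$. By \eqref{eq:jensen} and Lemma \ref{lem:lines}(ii) and (iii),
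\begin{equation}\label{eq:height}
\sum_{F(\lambda u_j+i\rho e)=0}|p_R(\lambda-it_K)|=O(\log\rho).
\end{equation}
The same holds for $G$ and $t_H$.

Let $Z_j$ be a subfamily of the zeros in \eqref{eq:height}, with density $\mu$. For each fixed $t$ we claim that
\begin{equation}\label{eq:move}
\sum_{Z_j}p_R(\lambda-it)=2(t_K-t)\int_\R\frac{\mu(s)\,\d s}{1+s^2}+O(\log\rho).
\end{equation}
Indeed, $p_R(\lambda)=p_1(\lambda/R)$. The vertical derivative of $p_1(z)$ equals $2/(1+s^2)$ on $\R$ and is $O(|z|^{-2})$ at infinity. By \eqref{eq:height} the points $\lambda/R$ stay away from $\pm i$. By Jensen's formula at most $C(r+R)$ zeros lie in $|\lambda|\leq r$. So \eqref{eq:move} follows from the mean value theorem and vague convergence. The same formula holds for $G$ and $t_H$.

The zeros of $a$ have non-zero density, as $u\notin L_2$, and are zeros of both $F$ and $G$. Taking $t=t_H$ in \eqref{eq:move} gives $t_K-t_H=O(\log\rho)$. The zeros of $b$ are zeros of $F$, and those of $\check b$ are zeros of $G$. Both have density $\theta w/2\pi$, which is non-zero as $u\notin L_1$. Taking $t=0$, we get a constant $c>0$, independent of $\rho$, with
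\begin{equation}\label{eq:first}
\sum_{(b\check b)(\lambda u_j+i\rho e)=0}p_R(\lambda)=c\,t_K+O(\log\rho).
\end{equation}

\emph{Step 2: exchanging the two directions.} The function $\beta(\eta)=\log|(b\check b)(i\eta)|$ is even. For real $\eta$ and $v\neq0$, and for $T>0$,
$$
\beta(\eta-Tv)-\beta(\eta+Tv)=\sum_{(b\check b)(i\eta+\lambda v)=0}p_T(\lambda).
$$
Indeed, the zeros satisfy the Blaschke condition in both half-planes, so by Hadamard's theorem the two sides differ by a constant multiple of $T$. As $T\to\infty$, the left side is $o(T)$ by Lemma \ref{lem:macro}(iv). The right side is $O(\log T)$ by \eqref{eq:io} and \eqref{eq:Lambda}. So the constant is zero.

We use this identity with $(\eta,v,T)=(\rho e,u_j,R)$ and with $(\eta,v,T)=(Ru_j,e,\rho)$. The left sides agree, so the sum in \eqref{eq:first} equals
\begin{equation}\label{eq:second}
\sum_{(b\check b)(iRu_j+\tau e)=0}p_\rho(\tau).
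\end{equation}

\emph{Step 3: the sum \eqref{eq:second} is $O(\log\rho)$.} We treat the zeros of $b$ with $\im\tau>0$, which are zeros of $F$. The other three cases are identical, with $-e$ in place of $e$ or $G$ in place of $F$. Fix a small $\epsilon>0$ and put $r=\epsilon R$.

By convexity, $\log|F(iRu_j+\tau e)|\leq\Lambda(Ru_j)+\gamma_j\im\tau$ on the upper half-disc of radius $r$, where
$$
\gamma_j=\frac{\Lambda(Ru_j+re)-\Lambda(Ru_j)}{r}\longrightarrow\gamma=\frac{h_K(u+\epsilon e)-h_K(u)}{\epsilon}.
$$
The Green function of this half-disc with pole $i\rho$ is $p_\rho-p_{r^2/\rho}$. By \eqref{eq:p} it is at least $p_\rho/2$ on $|\tau|\leq r/4$, once $r\geq4\rho$. Its sum over the zeros is at most $\Lambda(Ru_j)+\gamma_j\rho-\Lambda(Ru_j+\rho e)$. We use Lemma \ref{lem:lines}(iii) and the bound $\Lambda(Ru_j)\leq Rh_K(u_j)+\log M$. In the limit, the zeros with $|\tau|\leq r/4$ contribute at most
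$$
2\rho\big(\gamma-h_{K^u}(e)\big)+C\log\rho.
$$

By Lemma \ref{lem:macro}(iii), there are $o(R)$ zeros of $b$ with $r/4\leq|\tau|\leq R/\epsilon$. Each contributes $O(\rho/r)$, so their sum tends to $0$.

For $|\tau|\geq T=R/\epsilon$ we have $p_\rho\leq16\rho\,p_T/T$ by \eqref{eq:p}. By \eqref{eq:io} and \eqref{eq:Lambda},
$$
\sum_{\im\tau>0}p_T(\tau)\leq\Lambda(Ru_j)+Th_K(e)-\Lambda(Ru_j+Te)\leq CR
$$
for large $j$. So these zeros contribute at most $C\rho\epsilon$.

As $\epsilon\to0$, $\gamma$ tends to $h_{K^u}(e)$, which completes Step 3. Comparing with \eqref{eq:first} gives $|t_K|\leq C\log\rho$. We divide by $\rho$ and let $\rho\to\infty$.
\end{proof}

\subsection{Back to the Bodies}

\begin{theorem}\label{th:structure}
Let $K,H\subset\R^n$ be convex bodies with $g_K=g_H$. Then $K=A+B$ and $H=A-B$, where $A,B$ are compact convex sets with the following properties. Put $L_1=\{w_B=0\}$ and $L_2=\{w_A=0\}$.
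\begin{enumerate}
\renewcommand{\theenumi}{\roman{enumi}}
\item The measures $S_K^o$ and $S_H^o$ are concentrated on $L_1\cup L_2$. They are equal on $L_1$ and opposite on $L_2$.
\item For $S_K$-almost every $u\notin L_1\cup L_2$, the faces $K^u$ and $K^{-u}$ have the same orthogonal projection onto $L_1+L_2$.
\item If $H$ is not a translate of $K$ or $-K$, then $S_K^o$ is non-zero on each of $L_1$ and $L_2$, and both subspaces have dimension at least $2$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:dichotomy}, $|g_+|^2-|g_-|^2=(1-2\theta)(|f_+|^2-|f_-|^2)$, and the same holds with $f$ and $g$ exchanged. By \eqref{eq:E}, for almost every $s>0$,
$$
S_H^o=(1-2\theta(s,\cdot))S_K^o\qquad\text{and}\qquad S_K^o=(1-2\theta(s,\cdot))S_H^o.
$$
So for $|S_K^o|$-almost every $u$, the function $1-2\theta(\cdot,u)$ is almost everywhere equal to the constant $\d S_H^o/\d S_K^o(u)$, which is $\pm1$. With Lemma \ref{lem:macro}(ii), this gives (i).

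Lemma \ref{lem:faces} also holds for $e\in L_2$: replace $H$ by $-H$, which exchanges $a$ and $b$. Apply it to countable dense subsets of $L_1$ and $L_2$. Since $K^u=A^u+B^u$, we have $h_{K^u}(e_1+e_2)=h_{K^u}(e_1)+h_{K^u}(e_2)$ for $e_i\in L_i$. This gives (ii).

By \eqref{eq:E} and \eqref{eq:pair}, $S_K+S_{-K}=S_H+S_{-H}$. If $S_K^o$ vanishes on $L_2$ or on $L_1$, then $S_H=S_K$ or $S_H=S_{-K}$, and Minkowski's theorem applies. Otherwise, note that $\int_{L_i}u\,\d S_K^o=0$ for $i=1,2$, because the sum of these integrals vanishes and $L_1\cap L_2=\{0\}$. A non-zero odd measure on two antipodal points does not have this property. Hence $\dim L_i\geq2$.
\end{proof}

\section{Uniqueness up to Direct Summands}

\subsection{Connected Support}

\begin{corollary}\label{cor:connected}
If a convex body $K\subset\R^n$ is not determined, then $\supp S_K$ has two non-empty, relatively open and closed parts that lie in independent subspaces of codimension at least $2$. In particular, $K$ is determined if $\supp S_K$ is connected.
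\end{corollary}

\begin{proof}
For $u$ as in Theorem \ref{th:structure}(ii), there is $z\in K^u-K^{-u}$ orthogonal to $L_1+L_2$. Then
$$
w(u)=z\cdot u\leq\operatorname{diam}K\cdot\operatorname{dist}(u,L_1+L_2).
$$
So $\supp S_K$ is covered by three closed sets that are pairwise disjoint on the sphere: $L_1$, $L_2$, and a set at positive distance from $L_1+L_2$. By Theorem \ref{th:structure}(iii), it meets the first two.
\end{proof}

This covers all bodies with $C^1$ boundary. It also covers the non-smooth sums $A+B$ in which $A$ and $B$ are of class $C^2$, with positive curvature, in two proper subspaces that span $\R^n$ and intersect non-trivially. In both cases $\supp S_K$ is the whole sphere.

\subsection{Dimension at Most Six}

We need one fact about planar bodies.

\begin{lemma}\label{lem:plane}
Let $D\subset\R^2$ be a convex body with centroid $0$. For $z$ in the interior of $D-D$, let $\mu(z)$ be the centroid of $(D-z/2)\cap(D+z/2)$. Let $q\neq0$ be a positive semidefinite symmetric bilinear form. Let $c\in\R$, with $c=0$ if $q$ is degenerate. If $q(z,\mu(z))=c\det(z,\mu(z))$ for all $z$, then $D=-D$.
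\end{lemma}

\begin{proof}
The map $\mu$ is continuous. An extreme point of $D-D$ is $x-x'$ for a unique pair $x,x'\in D$, and $\mu(z)\to(x+x')/2$ as $z$ tends to it.

Suppose that $q=\ell\otimes\ell$ for a linear form $\ell$. Then $\ell(\mu)=0$. The gradient of $h_D(u)-h_D(-u)$ is almost everywhere of the form $x+x'$, so this function is constant in one direction. Being odd and homogeneous on $\R^2$, it is linear. So $D$ has a centre, which is its centroid.

Now let $q$ be definite, and suppose that $\lambda=\max h_D(u)/h_D(-u)$ exceeds $1$. At a maximizing $u$ we have $D^u\subset-\lambda D^{-u}$. Put $\kappa=(\lambda-1)/(2\lambda+2)$. At the two ends $z=x-x'$ of the face $(D-D)^u$,
$$
\frac{x+x'}2-\kappa z=\frac{x+\lambda x'}{\lambda+1}.
$$
By the inclusion, these two vectors are orthogonal to $u$, and either one of them vanishes or they point in opposite directions. If one vanishes, the hypothesis gives $q(z,z)=0$, which is absurd. Otherwise $\det(z,\mu(z))$ has opposite signs near the two ends, so it vanishes at points arbitrarily close to the face. At such points $\mu(z)$ is parallel to $z$ and $q(z,\mu(z))=0$, so $\mu(z)=0$. But near the face, $\mu(z)\cdot u$ is close to $(h_D(u)-h_D(-u))/2>0$. Hence $\lambda=1$.
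\end{proof}

\begin{theorem}\label{th:six}
Let $K,H\subset\R^n$ be convex bodies. Assume that $n\leq6$, or that $S_K^o$ is not concentrated on a subspace of codimension $2$. Then $g_K=g_H$ if and only if, up to translations,
$$
K=P\oplus Q\qquad\text{and}\qquad H=P\oplus(-Q),
$$
where $P$ or $Q$ may be a point. In particular, every directly indecomposable convex body of dimension at most $6$ is determined.
\end{theorem}

\begin{proof}
Only necessity needs proof, and we may assume that $H$ is not a translate of $\pm K$. Let $A,B,L_1,L_2$ be as in Theorem \ref{th:structure}, and put $m=n-\dim L_1-\dim L_2$. The hypothesis gives either $m\leq1$, or $n=6$ and $m=\dim L_1=\dim L_2=2$. If $m=0$, the sum $A+B$ is direct. So let $m\in\{1,2\}$.

After translations and a linear change of variables, points are written $(x,y,v)$ with $v\in\R^m$, and
$$
A=\{(x,0,v):x\in A',\ v\in A_x\},\qquad B=\{(0,y,v):y\in B',\ v\in B_y\}.
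$$
Here $A'$ and $B'$ are convex bodies with centroid $0$. The fibre of $K$ over $(x,y)$ is $E_{x,y}=A_x+B_y$.

\emph{Step 1: the fibres have the same widths.} Consider a boundary point over the interior of $A'\times B'$, with normal $u=(u_1,u_2,u_3)$. Then $u_3\neq0$. By Theorem \ref{th:structure}(ii), for almost every such point $K^{-u}$ meets the same fibre. Therefore
$$
w_{E_{x,y}}(u_3)=w(u)\geq w_{E_{x',y'}}(u_3)\qquad\text{for all }(x',y').
$$
By the coarea formula, for almost every $(x,y)$ this inequality holds for all $u_3\in\pm\supp S_{E_{x,y}}$. As $m\leq2$, the half-spaces with these normals cut out the difference body $E_{x,y}-E_{x,y}$. So this difference body contains all the others. By continuity, $w_{E_{x,y}}$ is constant in the interior of $A'\times B'$.

The functions $h_{E_{x,y}}(\pm u_3)$ are concave in $(x,y)$ with constant sum, so they are affine. Thus, in the interior,
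$$
h_{A_x}=h_{A_0}+x\cdot\alpha,\qquad h_{B_y}=h_{B_0}+y\cdot\alpha',
$$
with odd functions $\alpha,\alpha'$. We shall use the following observation. If $A_0=-A_0$ and $\alpha$ is linear, then $A=P\oplus A_0$ for some $P$, and
\begin{equation}\label{eq:split}
K=P\oplus(A_0+B),\qquad H=P\oplus\big(-(A_0+B)\big).
\end{equation}
If $m=1$, both conditions hold after a translation, and the proof is complete.

\emph{Step 2: the central fibres are symmetric.} Let $m=2$. A boundary point of $E_{x,y}$ with unit normal $u_3$ is a boundary point of $K$ with normal $N(u_3)=(-\alpha(u_3),-\alpha'(u_3),u_3)$. The map $N$ is odd. In the plane, $S_E$ is linear in $h_E$. Hence the part of $S_K$ on $\{u_3\neq0\}$ is the image of $|A'|\,|B'|\,|N|\,S_{E_{0,0}}$ under $N/|N|$.

By Theorem \ref{th:structure}(i), this part is even, so $A_0+B_0$ has a centre. The same argument for $H$ shows that $A_0-B_0$ has a centre. Therefore $A_0$ and $B_0$ have centres, and we translate them to $0$.

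The mixed area of an even and an odd function vanishes. So
$$
|A_x\pm B_y|=V-\QQ_{11}(x,x)-\QQ_{22}(y,y)\mp2\QQ_{12}(x,y).
$$
Here the quadratic form $\QQ$ is $\frac12\int_0^{2\pi}(\omega'^2-\omega^2)$, where $\omega=x\cdot\alpha+y\cdot\alpha'$ is restricted to the unit circle. By Wirtinger's inequality, $\QQ\geq0$, and $\QQ_{11}=0$ only if $\alpha$ is linear.

\emph{Step 3: the covariogram of the marginal.} For real $\xi$ near $0$, put
$$
p=p_1+ip_2=\frac{\int_{A'}\QQ_{11}(x,x)e^{-ix\cdot\xi}\,\d x}{\int_{A'}e^{-ix\cdot\xi}\,\d x},\qquad
\mathbf x=\mathbf x_1+i\mathbf x_2=\frac{\int_{A'}x\,e^{-ix\cdot\xi}\,\d x}{\int_{A'}e^{-ix\cdot\xi}\,\d x}.
$$
Define $q(\eta)$ and $\mathbf y(\eta)$ from $B'$ in the same way. The identity $|F(\xi,\eta,0)|=|G(\xi,\eta,0)|$ becomes
$$
\big|V-p-q-2\QQ_{12}(\mathbf x,\mathbf y)\big|^2=\big|V-p-\bar q+2\QQ_{12}(\mathbf x,\bar{\mathbf y})\big|^2.
$$
The functions $p_1,\mathbf x_1$ are even in $\xi$, while $p_2,\mathbf x_2$ are odd. The odd part of this identity in $\xi$ is
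\begin{align*}
p_2q_2&=4\big[\QQ_{12}(\mathbf x_1,\mathbf y_1)\QQ_{12}(\mathbf x_2,\mathbf y_2)-\QQ_{12}(\mathbf x_1,\mathbf y_2)\QQ_{12}(\mathbf x_2,\mathbf y_1)\big]\\
&=4\det\QQ_{12}\,\det(\mathbf x_1,\mathbf x_2)\det(\mathbf y_1,\mathbf y_2).
\end{align*}
If $q_2\not\equiv0$, it follows that $p_2=c\det(\mathbf x_1,\mathbf x_2)$ for a constant $c$. If $\QQ_{11}$ is degenerate, then $\det\QQ_{12}=0$ because $\QQ\geq0$, and so $c=0$. If instead $q_2\equiv0$, the same relation holds for $B$ with $c=0$. Replacing $H$ by $-H$ exchanges $A$ and $B$, so we may assume the relation for $A$.

Multiply it by $|\widehat{\one_{A'}}|^2$, extend it to all $\xi$ by analyticity, and invert the Fourier transform. We get
$$
\int_{(A'-z/2)\cap(A'+z/2)}\Big[\QQ_{11}(z,x)+\frac c2\det(z,x)\Big]\,\d x=0\qquad\text{for all }z.
$$
If $\QQ_{11}\neq0$, Lemma \ref{lem:plane} gives $A'=-A'$. Since $A_{-x}=-A_x$, we then have $A=-A$ and $H=-K$, which was excluded. So $\QQ_{11}=0$, the function $\alpha$ is linear, and \eqref{eq:split} holds.
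\end{proof}

\begin{remark}
For $n\geq7$, the cases $m\geq2$ remain open. Equal projections of opposite faces do not by themselves force a direct sum. In a triangular antiprism, for instance, opposite lateral faces have the same projection onto the axis. A complete classification would need to control the distribution of area within these faces, which the $O(\log\rho)$ estimates of Lemma \ref{lem:faces} do not do.
\end{remark}

\end{document}
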